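\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\bi}{\mathbf i}
\newcommand{\bs}{\mathbf s}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ad}{ad}
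\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{\large\bf Surgery, Holonomy and $\SU(N)$-Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Culler, Daemi and Xie showed that for $N\leq4$ the $\SU(N)$-instanton Floer complexes of $N+1$ consecutive Dehn fillings fit into an exact $(N+1)$-gon. In this paper, a short proof of their theorem is given. The proof works for every $N$, and so it also establishes their conjecture. The theorem is reduced to the acyclicity of a cube of $2$-handle cobordisms. After a holonomy perturbation, the generators of this cube cancel in pairs along explicit instantons of zero energy.
\end{abstract}

\tableofcontents

\section{Introduction}

Floer's exact triangle \cite{Fl} relates the instanton homology groups of three Dehn surgeries on a knot, and lifts the surgery formula for the Casson invariant to homology. It has been proved in two quite different ways. Floer's own argument was written up by Braam and Donaldson \cite{BD}; see also \cite{Wa} and \cite[Section 2]{KM04}. There the Chern--Simons functional is deformed by a large holonomy perturbation along the knot, until the generators of one complex become the union of the generators of the other two. The second argument is due to Scaduto \cite{Sc} and is modeled on \cite{OS,KM11b}. It builds maps and homotopies all the way around the triangle from families of metrics, and recognizes the identity map by stretching along a copy of $S^1\times S^2$.

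Kronheimer and Mrowka extended instanton homology to the groups $\SU(N)$ in \cite{KM11a}. Culler, Daemi and Xie \cite{CDX} discovered a surgery relation for this theory, which has the shape of an $(N+1)$-gon. They proved it for $N\leq 4$ by the second method, and conjectured it for all $N$. Their proof uses associahedra of Gibbons--Hawking metrics, a degree computation for reducible instantons on a manifold with an $S^1\times S^2$ end, and a transversality theory for reducible connections. The last step involves a case-by-case estimate of energies, which is the source of the bound on $N$. For $N=2$ and integral homology spheres, where the trivial connection needs further care, a detailed proof was given by Daemi, Lidman and Miller Eismeier \cite{DLME}.

In this article we return to the first method. None of the constructions just listed is needed, and the value of $N$ plays no role.

\subsection{Statement of Results}

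Let $N\geq2$ and $[N]=\{0,\dots,N-1\}$. Let $\cY$ be a compact connected oriented $3$-manifold bounded by a torus, $w$ a closed oriented $1$-manifold in its interior, and $\lambda,\mu\subset\partial\cY$ curves with $\lambda\cdot\mu=1$. Write $Y_j$ for the Dehn filling along $\lambda+j\mu$, and $K_j\subset Y_j$ for the core of the filling, oriented like $\mu$. For $S\subseteq[N]$ put
\[
 \gamma_S={\rm P.D.}(w+\sigma_SK_{|S|})\in H^2(Y_{|S|};\Z),\qquad \sigma_S=\sum_{i\in S}i .
\]
A pair $(Y,\gamma)$ is \emph{$N$-admissible} if $\gamma$ takes a value coprime to $N$ on some closed oriented surface, or if $N=2$ and $Y$ is an integral homology sphere. Such a pair has an instanton Floer complex $\fC^N_*(Y,\gamma)$. As in \cite{CDX}, the coefficients are $\Z/2$.

\begin{theorem}\label{polygon}
Let $N\geq2$, and assume that $(Y_{|S|},\gamma_S)$ is $N$-admissible for every $S\subseteq[N]$. Then there is an exact $(N+1)$-gon whose vertices are the complexes
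\[
 \bigoplus_{|S|=j}\fC^N_*(Y_j,\gamma_S),\qquad 0\leq j\leq N.
\]
\end{theorem}

For $N\leq4$ this is \cite[Theorem 1.6]{CDX}, and in general it is \cite[Conjecture 1.7]{CDX}. We also prove the refined form given in \cite[Subsection 6.2]{CDX}, which provides an exact $N$-cube and the degrees of its maps. This is Theorem \ref{main} below. The spectral sequences and the Euler characteristic formula of \cite[Corollaries 1.8 and 1.9]{CDX} are formal consequences, and therefore hold for all $N$.

The maps from $Y_j$ to $Y_k$ with $j<k$ count instantons on $2$-handle cobordisms. The maps that close up the polygon are obtained by linear algebra. We do not compare the latter with the maps that \cite{CDX} defines using a cobordism with a lens space end; the statements above do not involve such a comparison.

\subsection{Outline of Contents}

In Section \ref{algebra} we observe that an acyclic cube of complexes can always be completed to an exact cube. In Section \ref{topology} we obtain the manifolds $Y_j$ by surgery on subsets of $N$ parallel copies of $K_0$. The $N$ handles are then disjoint and can slide past each other. This is the setting of the link surgery cubes of \cite{OS,Bl,KM11b,Sc}, and no lens space or $S^1\times S^2$ is ever split off.

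The reason for acyclicity is the following. Let $\zeta=e^{2\pi\bi/N}$. In Section \ref{geometry} we choose a holonomy perturbation which undoes the $i^{\rm th}$ surgery for every flat connection whose holonomy along $\mu$ lies in $\zeta^i\cU$. Here $\cU\subset\SU(N)$ is an open set on which the logarithm is defined. The $N$ sets $\zeta^i\cU$ cover $\SU(N)$, so every generator of the cube has a partner in at least one of the $N$ directions. In Section \ref{moduli} we show that all instantons have non-negative energy, and that partners are joined by exactly one instanton of zero energy, which is regular. In Section \ref{floer} we deduce that the differential contains an invertible triangular block of half the total size. The routine choices of small generic perturbations are left to Section \ref{regularity}.

The use of a class function of the holonomy to imitate a surgery, together with the Chern--Simons filtration, is Floer's idea \cite{Fl,BD}. The strategy of isolating the zero energy part of a map by a positivity property comes from Seidel's exact sequence for a Dehn twist \cite{Se}, whose horizontal sections are the model for our zero energy instantons. For the symplectic picture of Dehn twists on moduli spaces of flat connections, see \cite{WW}. What we add is the covering argument and the treatment of the $2$-handle in Lemma \ref{key} and Section \ref{moduli}. From \cite{CDX} we take only definitions. The results we quote are the foundations of instanton Floer theory \cite{Uh,Do,Kr,KM11a,KM11b}, and they are stated where they are used.

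\subsection{Conventions}

Matrices carry the inner product $\langle x,y\rangle=\operatorname{Re}\tr(xy^*)$. Connections on a $\mathrm U(N)$-bundle induce a fixed connection on the determinant, gauge transformations have determinant $1$, and $F_A$ is the trace-free part of the curvature. A $2$-form $G$ on a $4$-manifold satisfies
\[
 -\int\langle G\wedge G\rangle=\|G^-\|^2-\|G^+\|^2 ,
\]
where unlabeled norms are $L^2$ norms. We put $8\pi^2\kappa(A)=-\int\langle F_A\wedge F_A\rangle$, and normalize the Chern--Simons functional by $d\CS_B(b)=2\int\langle b\wedge F_B\rangle$. A \emph{cylinder function} is a smooth conjugation invariant function of the holonomies along finitely many based loops, averaged over a disc of parallel copies of these loops \cite[Section 3]{KM11a}. A critical point is \emph{non-degenerate} if the kernel of its Hessian is tangent to the gauge orbit.

\section{Homological Algebra of the Surgery Cube}\label{algebra}

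We first recall two definitions from \cite{CDX}. An \emph{exact $n$-gon} is an $n$-periodic sequence of complexes $(C_j,d)$, with an $n$-periodic system of maps $f^j_l:C_j\to C_l$ for $j<l\leq j+n$, such that
\[
 df^j_l+f^j_ld+\sum_{j<k<l}f^k_lf^j_k=\begin{cases}0&l<j+n,\\1&l=j+n.\end{cases}
\]

Consider the directed graph whose vertices are the subsets of $[N]$, with edges $S\to S\sqcup\{i\}$ and one \emph{connecting edge} $[N]\to\emptyset$. By a path we mean a directed path of length between $1$ and $N+1$. There is a path from $S$ to $T$ exactly when $S\subsetneq T$ or $|T|\leq|S|$, and it uses the connecting edge exactly in the second case. An \emph{exact $N$-cube} consists of complexes $(C_S,d)$ and a map $f_q:C_S\to C_T$ for each path $q$ from $S$ to $T$, such that the sums $f^S_T=\sum_qf_q$ satisfy
\begin{align}
 df^S_T+f^S_Td+\sum_{S\subsetneq R\subsetneq T}f^R_Tf^S_R&=0&&\text{if }S\subsetneq T,\label{cube1}\\
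 df^S_T+f^S_Td+\sum_{S\subsetneq R\text{ or }R\subsetneq T}f^R_Tf^S_R&=\delta_{S,T}&&\text{if }|T|\leq|S|.\label{cube2}
\end{align}
Grouping the subsets by cardinality turns an exact $N$-cube into an exact $(N+1)$-gon.

By a \emph{cube complex} we mean a finite dimensional vector space $C=\bigoplus_SC_S$ with a differential $D$ whose component $D^S_T:C_S\to C_T$ vanishes unless $S\subseteq T$.

\begin{lemma}\label{complete}
Let $(C,D)$ be an acyclic cube complex, and for each $S$ let $C'_S$ be a finite dimensional complex homotopy equivalent to $(C_S,D^S_S)$. Then the $C'_S$ are the vertices of an exact $N$-cube.

Suppose also that the complexes and equivalences are $\Z/2$-graded, and that $D^S_T$ has degree $1+m_T-m_S$ for some integers $m_S$. Then $f_q$ can be taken to have this degree for each path $q$ from $S$ to $T$ which avoids the connecting edge.
\end{lemma}

\begin{proof}
Over a field, a complex is the direct sum of its homology and of two-dimensional complexes $x\mapsto y$. Such a summand of $C_S$ can be cancelled in $C$: delete $x$ and $y$, and replace each matrix entry $\langle Da,b\rangle$ by $\langle Da,b\rangle+\langle Da,y\rangle\langle Dx,b\rangle$. This produces an acyclic cube complex with the same degrees. We may also add such summands. Hence we can assume that $C_S=C'_S$.

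Choose $J:C\to C$ with $DJ+JD=1$. Put $f^S_T=D^S_T$ if $S\subsetneq T$, and $f^S_T=J^S_T$ if $|T|\leq|S|$. Then \eqref{cube1} is a component of $D^2=0$, and \eqref{cube2} is a component of $DJ+JD=1$. Take $f_q=f^S_T$ for one path $q$ from $S$ to $T$, and $f_q=0$ for the others.
\end{proof}

\section{Topology of the Surgery Cube}\label{topology}

\subsection{Cobordisms and Bundles}

Write $Y_0=\cY\cup(\Delta\times S^1)$, where $\Delta$ is a disc bounded by $\lambda$, and $S^1=\R/\Z$ is parallel to $\mu$ and has coordinate $\tau$. Fix disjoint discs $\Delta_i$, $i\in[N]$, in the interior of $\Delta$. On a circle bundle we denote by $v$ the generator of the action of $\R/\Z$. A connection form is an invariant real $1$-form $\theta$ with $\theta(v)=1$.

Let $s$ be the coordinate on $\R$. Remove the center of $\{0\}\times\Delta_i$ from $\R\times\Delta_i$, and let $X_i$ be a circle bundle over the remainder which is a Hopf bundle around the puncture. Then $X_i$ is simply connected. Choose a connection form $\theta$ on it with the following properties.
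\begin{itemize}
\item[(X1)] Let $X_i^-$ be the part of $X_i$ over the union of $\{s\leq-1\}$ and $\R\times(\text{a collar of }\partial\Delta_i)$. Then $X_i^-$ is a product bundle with $\theta=d\tau$. It is thus a connected subset of $\R\times Y_0$, and this orients $X_i$.
\item[(X2)] Over $\{s\geq1\}$, the pair $(X_i,\theta)$ is pulled back from $\{1\}\times\Delta_i$.
\item[(X3)] Over a small punctured ball, $X_i$ is the oriented manifold $(-\infty,0]\times S^3$, where $S^3$ is the round sphere of radius $2$. Here $\theta$ is the standard connection form on $S^3$, and $d\theta=-*\theta$ on $S^3$.
\end{itemize}
The standard form satisfies $d\theta=\pm*\theta$, so (X3) just selects one of the two Hopf bundles. We call the region in (X3) the \emph{spherical end}, and write $t$ for its first coordinate. On $S^3$, the form $-\theta\wedge d\theta$ is the volume form normalized to have integral $1$. On the spherical end,
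\begin{equation}\label{duality}
 d\theta+dt\wedge\theta\ \text{ is anti-self-dual},\qquad d\theta-dt\wedge\theta\ \text{ is self-dual}.
\end{equation}

Define $Y_S$ by replacing $\Delta_i\times S^1\subset Y_0$ with the slice $\{s=1\}$ of $X_i$, for each $i\in S$. Thus $Y_S=\cY\cup V_S$, where $V_S$ is a circle bundle over $\Delta$ with a connection form $\theta$. The part of $V_S$ over $\Delta_i$ is called the $i^{\rm th}$ \emph{tube}. For $S\subseteq T$ and $\bs=(s_i)\in\R^{T\setminus S}$, define $W^S_T(\bs)$ by replacing $\R\times\Delta_i\times S^1\subset\R\times Y_S$ with $X_i$, translated by $s_i$, for each $i\in T\setminus S$. This is a cobordism from $Y_S$ to $Y_T$ with $|T\setminus S|$ spherical ends. We write $\overline W{}^S_T$ for the compact cobordism obtained by filling in the spherical ends and truncating the other two.

Fix a metric on $Y_0$. Extend the product metric from $X_i^-$ over $X_i$, so that it is a product for $s\geq1$ and on the spherical end. This gives metrics on all the $W^S_T(\bs)$.

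Let $\Lambda$ be a Hermitian line bundle with connection on $Y_0$, with $c_1(\Lambda)={\rm P.D.}(w)$, which is trivial as a bundle with connection over $\Delta\times S^1$. Over $X_i$ take the trivial line bundle with the connection $d+2\pi\bi\,i\,\theta$. Over $X_i^-$ the gauge transformation $e^{2\pi\bi\,i\tau}$ identifies it with the product connection. We obtain line bundles with connection, still called $\Lambda$, on all the $Y_S$ and $W^S_T(\bs)$. Put $E=\Lambda\oplus\underline\C^{N-1}$.

\begin{lemma}\label{identify}
The pair $(Y_S,c_1(E))$ is diffeomorphic to $(Y_{|S|},\gamma_S)$.
\end{lemma}

\begin{proof}
The form $\theta\wedge d\theta$ is closed on $X_i$ and vanishes on $X_i^-$. By (X3) and Stokes' theorem, its integral over the $i^{\rm th}$ tube is $-1$ for $i\in S$. Let $\theta_0$ be a closed connection form on $V_S$. As $\theta-\theta_0$ and $d\theta$ are pulled back from $\Delta$, we have $\theta\wedge d\theta=\theta_0\wedge d\theta$. Therefore
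\[
 -|S|=\int_{V_S}\theta_0\wedge d\theta=\int_{\partial\cY}\theta_0\wedge d\tau=\int_\lambda\theta_0 .
\]
So $\theta_0$ integrates to zero on $\lambda+|S|\mu$, which must be the meridian of the solid torus $V_S$. For $i\in S$, the Chern form of $\Lambda$ on the $i^{\rm th}$ tube is $-i\,d\theta$. Its product with $\theta_0$ has integral $i$, so it is dual to $i$ times a fiber. A fiber is a core of $V_S$.
\end{proof}

The function $s$ has one critical point on $\overline W{}^S_{S\sqcup\{i\}}$, where it has the form $|z_1|^2-|z_2|^2$. Hence this manifold is the $2$-handle cobordism from $Y_{j-1}$ to $Y_j$, where $j=|S|+1$. Let $\nu$ generate the kernel of $H_1(\partial\cY)\to H_1(\cY)$, and put $n_j=(\lambda+j\mu)\cdot\nu$. If $n_{j-1}=0$, the attaching circle has infinite order in homology, so $b_1$ drops by one and the signature is $0$. Otherwise the rational framing of the handle is $-1-(\mu\cdot\nu)/n_{j-1}=-n_j/n_{j-1}$. Its sign is the signature, and $b_1$ rises by one if it is zero. Since $\chi=1$, the number
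\begin{equation}\label{iota}
 \iota_j:=\tfrac12\big(\chi+\sigma+b_1(Y_j)-b_1(Y_{j-1})\big)
\end{equation}
is $1$ if $n_j=0$ or $n_{j-1}n_j<0$, and is $0$ otherwise. It is the number called $\ep'_j$ in \cite{CDX}.

\subsection{Admissibility}

\begin{lemma}\label{cases}
Under the hypothesis of Theorem \ref{polygon}, one of the following holds.
\begin{itemize}
\item[{\rm(A)}] There is a closed oriented surface $\Sigma\subset\cY$ with $w\cdot\Sigma$ coprime to $N$.
\item[{\rm(B)}] $N=2$, each $Y_j$ is an integral homology sphere, and $\mu$ is null-homologous in $\cY$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $H_2(\cY)\to H_2(Y_j)$ is onto unless $\lambda+j\mu$ is torsion in $H_1(\cY)$, and this happens for at most one $j$. Suppose that (A) fails. Then $N=2$, and $Y_j$ is an integral homology sphere for all the other $j\in\{0,1,2\}$. Hence $H_1(\cY)=\Z$, and $\lambda$, $\lambda+\mu$, $\lambda+2\mu$ form an arithmetic progression in $\{-1,0,1\}$. If $\mu\neq0$, then $\lambda+\mu=0$, and $H_2(Y_1)$ is generated by a surface meeting $K_1$ once. One of $\gamma_{\{0\}}$ and $\gamma_{\{1\}}$ is even on this surface, contrary to the hypothesis. So $\mu=0$, and (B) holds.
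\end{proof}

In Case (B) we write $\Theta$ for the connection on $Y_S$ whose adjoint connection is trivial.

\section{Geometry of the Surgery Cube}\label{geometry}

\subsection{A Class Function}

Fix $r$ with $\pi(1-1/N)<r<\pi$. Let $\cU\subset\SU(N)$ be the open set of elements $e^\xi$, where $\xi\in\su(N)$ has all its eigenvalues of modulus less than $r$. Let $\phi:\R\to[0,1]$ be a smooth even function, supported in $(-\pi,\pi)$ and equal to $1$ on $[-r,r]$. If $g\in\SU(N)$ has eigenvalues $e^{\bi x_k}$ with $|x_k|\leq\pi$, put
\[
 \Psi(g)=\sum_k\int_0^{x_k}\phi(x)\,x\,dx .
\]
This is a smooth non-negative class function. Its gradient is an equivariant map $\psi:\SU(N)\to\su(N)$, defined by $\frac d{dz}\Psi(e^{z\eta}g)|_{z=0}=\langle\psi(g),\eta\rangle$. For $g=\exp(\bi\diag x)$ as above, $\psi(g)=\bi\diag\bar y$, where $y_k=\phi(x_k)x_k$ and $\bar y$ is the orthogonal projection of $y$ to the vectors with sum zero. In particular, $\psi=\log$ on $\cU$.

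\begin{lemma}\label{group}
\begin{itemize}
\item[{\rm(i)}] The sets $\zeta^i\cU$, $i\in[N]$, cover $\SU(N)$.
\item[{\rm(ii)}] If $0\leq c<1$ and $g=e^{c\psi(g)}$, then $g=1$.
\item[{\rm(iii)}] Put $g'=ge^{-\psi(g)}$. There is a constant $C$ with $\langle\psi(g),g'-1\rangle\geq-C|g'-1|^2$ for all $g$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $g$ diagonal. For (i), write $g=\zeta^i\exp(\bi\diag x)$ with $\sum x_k=0$, choosing $i$ and $x$ so that $|x|$ is minimal. Let $e_k$ be a standard basis vector. Adding $\pm2\pi\bar e_k$ to $x$ multiplies the exponential by $\zeta^{\mp1}$, and changes $|x|^2$ by $\pm4\pi x_k+4\pi^2(1-1/N)$. So $|x_k|\leq\pi(1-1/N)<r$.

For the other two parts, let $x$ and $y$ be as in the formula for $\psi$. Suppose $g=e^{c\psi(g)}$ with $0\leq c\leq1$. Then $c\bar y\equiv x$ modulo $2\pi\Z^N$. Since $|x_k|\leq\pi$, we get
\[
 |x|\leq c|\bar y|\leq c|y|\leq c|x| .
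\]
This proves (ii). For $c=1$ it shows that $g'=1$ forces $\bar y=y=x$, so that $\sum x_k=0$ and all $|x_k|<\pi$. These two conditions are open in $\SU(N)$. Thus near the compact set $\{g'=1\}$ we have $g'=e^\eta$, where $\eta=\bi\diag(x-\bar y)$ is small, and
\[
 \langle\psi(g),\eta\rangle=y\cdot x-|\bar y|^2\geq y\cdot(x-y)\geq0 .
\]
As $g'-1=\eta+O(|g'-1|^2)$, (iii) holds near this set. Elsewhere $|g'-1|$ is bounded below.
\end{proof}

\subsection{Holonomy along the Fibers}

Let $A$ be an $\SU(N)$-connection on the total space of a circle bundle. Let $h=h_A$ be the gauge transformation given by the inverse of parallel transport around the fibers. With this convention $d+\xi\theta$, for constant $\xi$, has $h=e^\xi$. For a form $\omega$ with values in the adjoint bundle, put $\av(\omega)=\int_0^1\tau^*\omega\,d\tau$, where the flow of $v$ is lifted by parallel transport. The usual formulas for the variation $\dot h$ in a direction $a$, and for the derivative of $h$, read
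\begin{equation}\label{variation}
 \dot h\,h^{-1}=\av(a(v)),\qquad (d_Ah)\,h^{-1}=-\av(\iota_vF_A).
\end{equation}
We set
\[
 \Phi=\psi(h),\qquad A'=A-\Phi\theta .
\]
Both depend on $A$ in a gauge equivariant way. The section $\Phi$ is uniformly bounded, commutes with $h$, and is parallel along the fibers. Consequently
\begin{equation}\label{prime}
 F_{A'}=F_A-\Phi\,d\theta-d_A\Phi\wedge\theta,\qquad d_{A'}\Phi=d_A\Phi,\qquad h_{A'}=he^{-\Phi}.
\end{equation}

\subsection{Connections on the Three-Sphere}

The linearization of $B\mapsto*(F_B-c\,\Phi\,d\theta)$ at the product connection on $S^3$ is the self-adjoint operator
\[
 Q_c\,b=*\big(db-c\av(b(v))\,d\theta\big).
\]
It annihilates exact forms, and $Q_c(\eta\theta)=(c-1)\eta\theta$ for constant $\eta\in\su(N)$.

\begin{lemma}\label{sphere}
For $0\leq c<1$, every solution of $F_B=c\,\Phi\,d\theta$ on $S^3$ is gauge equivalent to the product connection. The kernel of $Q_c$ on coclosed forms is zero for $c\neq1$, and consists of the forms $\eta\theta$ for $c=1$.
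\end{lemma}

\begin{proof}
A solution has $\iota_vF_B=0$, so $h$ and $\Phi$ are parallel by \eqref{variation}. Then $B-c\,\Phi\theta$ is flat, hence trivial, and so $h=e^{c\Phi}$. By Lemma \ref{group}(ii), $h=1$ and $B$ is flat. Likewise, if $Q_cb=0$ then $\iota_vdb=0$, so $\eta=\av(b(v))$ is constant. Then $b-c\eta\theta$ is closed, hence exact, and integration over a fiber gives $\eta=c\eta$.
\end{proof}

The next lemma is the main estimate of the paper. The Cauchy--Schwarz inequality bounds its left side by the first power of the norm; we need the square.

\begin{lemma}\label{key}
There is a constant $C_0\geq1$ such that every $\SU(N)$-connection $B$ on $S^3$ satisfies
\[
 I(B):=\int_{S^3}\theta\wedge\langle\Phi,F_B-\Phi\,d\theta\rangle\ \leq\ C_0\,\|F_B-\Phi\,d\theta\|^2 .
\]
If $h$ takes values in $\cU$, then $-I(B)$ satisfies the same bound.
\end{lemma}

\begin{proof}
Put $\delta=\|F_B-\Phi\,d\theta\|$. All constants below are independent of $B$. Since $I(B)=O(\delta)$, we may assume that $\delta$ is small. As $\iota_vd\theta=0$, \eqref{variation} gives $\|d_B\Phi\|=O(\delta)$, and then \eqref{prime} gives $\|F_{B'}\|=O(\delta)$.

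A connection on $S^3$ whose curvature $F$ is small in $L^2$ is gauge equivalent to $d+b$ with $\|b\|_{L^2_1}\leq C\|F\|$. Indeed, Uhlenbeck's compactness theorem \cite{Uh} makes it close to the product connection, and in Coulomb gauge the estimate follows from $H^1(S^3)=0$. So we may assume that $B'=d+b$ with $\|b\|=O(\delta)$. Then also $\|d\Phi\|=O(\delta)$. Integrating by parts,
\begin{equation}\label{byparts}
 I(B)=\int\theta\wedge\langle\Phi,F_{B'}\rangle
 =\int\theta\wedge d\langle\Phi,b\rangle+O(\delta^2)
 =\int\langle\Phi,b(v)\rangle\,\theta\wedge d\theta+O(\delta^2).
\end{equation}

Fix a fiber and a point $p$ on it, and let $m=\int_0^1|b(v)|\,d\tau$ along this fiber. Parallel transport for $B'$ along any part of the fiber is $1+O(m)$. Hence $\Phi=\Phi(p)+O(m)$ on the fiber, and $h_{B'}(p)-1=\int_0^1b(v)\,d\tau+O(m^2)$. By \eqref{prime} and Lemma \ref{group}(iii),
\[
 \int_0^1\langle\Phi,b(v)\rangle\,d\tau=\langle\Phi(p),h_{B'}(p)-1\rangle+O(m^2)\geq-Cm^2 .
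\]
The average of $m^2$ over all fibers is $O(\delta^2)$. Since $\theta\wedge d\theta$ is a negative multiple of the volume form, \eqref{byparts} gives $I(B)\leq C_0\delta^2$. If $h$ takes values in $\cU$, then $h_{B'}=1$, and we get $|I(B)|\leq C_0\delta^2$.
\end{proof}

\subsection{The Perturbed Chern--Simons Functionals}

The connection on $\Lambda$ has trivial holonomy around each fiber. So a connection on $E$ has a fiber holonomy $h$ of determinant $1$, defined outside the interior of $\cY$. On the $i^{\rm th}$ tube, and on $X_i$, we subtract the central form $\frac{2\pi\bi\,i}N\theta$ and regard connections on $E$ as $\SU(N)$-connections. The fiber holonomy of this $\SU(N)$-connection is $h_i=\zeta^{-i}h$. We put $\Phi_i=\psi(h_i)$.

Let $\fp$ be a cylinder function supported in the interior of $\cY$, and define the $2$-form $P(B)$ by $d\fp_B(b)=2\int\langle b\wedge P(B)\rangle$. On $Y_S$ we use the functional
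\[
 \cL_S=\CS+\fq_S,\qquad \fq_S=\fp-2\sum_{i\in S}\int_{i^{\rm th}\text{ tube}}\Psi(h_i)\,\theta\wedge d\theta .
\]
Each term of $\fq_S$ is a cylinder function. By \eqref{variation}, the critical points are the solutions of
\begin{equation}\label{critical}
 F_B+P(B)-\sum_{i\in S}\Phi_i\,d\theta=0,
\end{equation}
where the $i^{\rm th}$ term is supported in the $i^{\rm th}$ tube. The following is proved in Subsection \ref{nondeg-proof}.

\begin{prop}\label{nondeg}
There are arbitrarily small $\fp$, independent of $S$, with the following properties. Each $\cL_S$ has finitely many critical points, all non-degenerate. They are irreducible, except for $\Theta$ in Case {\rm(B)}. The Floer complex of $\cL_S$ is homotopy equivalent to $\fC^N_*(Y_{|S|},\gamma_S)$ by a continuation map.
\end{prop}

Fix such a $\fp$. Let $\cR_S$ be the set of irreducible critical points of $\cL_S$, which we call \emph{generators}. For any critical point $\alpha$, equations \eqref{critical} and \eqref{variation} show that $h$ is parallel over $V_S$. We denote its conjugacy class in $\SU(N)$ by $\hol(\alpha)$.

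\begin{lemma}\label{partner}
For $i\notin S$ there is a bijection $\alpha\mapsto\alpha^i$, preserving $\hol$, between the elements of $\cR_S$ and of $\cR_{S\sqcup\{i\}}$ for which $\hol$ lies in $\zeta^i\cU$.
\end{lemma}

\begin{proof}
On the $i^{\rm th}$ tube of either manifold, the equation is $F_B=\Phi_i\,d\theta$; in $Y_S$ we have $d\theta=0$ there. Let $B$ be a solution with $h_i$ in $\cU$. By \eqref{prime}, $B'$ is flat with trivial fiber holonomy. So there is a trivialization over the tube, unique up to a constant, in which $B'=d$ and $B=d+\xi\theta$. Here $\xi=\log h_i$ is constant. Conversely, $d+\xi\theta$ is a solution for all $\xi\in\log\cU$. The two tubes and their forms $\theta$ agree near the boundary. We define $\alpha^i$ by exchanging the tubes and keeping the formula $d+\xi\theta$. This operation is reversible and preserves stabilizers.
\end{proof}

\section{Moduli Spaces of Anti-Self-Dual Connections}\label{moduli}

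\subsection{The Energy Inequality}

Put $\ep_0=1/(4C_0)$. Fix a smooth function $\ep(t)$ with values in $[0,\ep_0]$, equal to $\ep_0$ for $t\leq-2$ and to $0$ for $t\geq-1$. Regard it as a function on $X_i$ supported in the spherical end. For a connection $A$ on $W^S_T(\bs)$, define the perturbed curvature
\[
 G(A)=F_A+P(A)-\sum_{i\in T}\Phi_i\,(d\theta+\ep\,dt\wedge\theta).
\]
Here $P$ is computed on the slices $\{s\}\times\cY$. The $i^{\rm th}$ term is supported in $X_i$ if $i\in T\setminus S$. If $i\in S$, it is supported in the product of $\R$ with the $i^{\rm th}$ tube, where we set $\ep=0$. Our equation is
\begin{equation}\label{asd}
 G(A)^+=0 .
\end{equation}
On a cylindrical region modeled on $Y_R$, it is the downward gradient flow of $\cL_R$, up to a constant factor. By \eqref{duality}, on a spherical end we have
\begin{equation}\label{ends}
 G(A)^\pm=\big(F_A-(1\mp\ep)\,\Phi_i\,d\theta\big)^\pm .
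\end{equation}
So for $t\leq-2$, \eqref{asd} is the gradient flow of the Chern--Simons functional of $S^3$ perturbed by a sum of cylinder functions. By Lemma \ref{sphere} with $c=1-\ep_0$, the only critical point of that functional is the product connection, and it is non-degenerate. This is the purpose of $\ep$: for $\ep=0$, all the connections $d+\xi\theta$ with $\xi\in\log\cU$ would be critical.

Let $\alpha$ and $\beta$ be critical points of $\cL_S$ and $\cL_T$. A \emph{connection from $\alpha$ to $\beta$} is one which, in a suitable gauge, converges exponentially to $\alpha$ and $\beta$ as $s\to\mp\infty$, and to the product connection on each spherical end. Its \emph{energy} is
\[
 \cE(A)=8\pi^2\kappa(A)+\fq_S(\alpha)-\fq_T(\beta).
\]
This is unchanged by deformations of $A$ with fixed limits.

\begin{prop}\label{energy}
Every connection $A$ from $\alpha$ to $\beta$ satisfies
\[
 \|G(A)\|^2\leq2\cE(A)+4\|G(A)^+\|^2 .
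\]
If each $h_i$ takes values in $\cU$ on the corresponding spherical end, then also
\[
 \|G(A)\|^2\leq-2\cE(A)+4\|G(A)^-\|^2 .
\]
In particular, a solution of \eqref{asd} has $\cE(A)\geq0$, and $\cE(A)=0$ implies $G(A)=0$.
\end{prop}

\begin{proof}
Let $G_0$ be defined like $G=G(A)$, but with $\ep=0$. The terms of $G_0-F_A$ have disjoint supports. Each has square zero, because $P(A)$ has no $ds$ component and $d\theta$ is pulled back from a $3$-manifold. So
\[
 -\int\langle G_0\wedge G_0\rangle=8\pi^2\kappa(A)-2\int\langle F_A\wedge P(A)\rangle+2\sum_i\int\langle\Phi_i,F_A\rangle\wedge d\theta .
\]
In temporal gauge, the middle term is $-\int\frac{d\fp}{ds}ds=\fp(\alpha)-\fp(\beta)$. Next,
\[
 \langle\Phi_i,F_A\rangle\wedge d\theta=\theta\wedge\langle\Phi_i,\iota_vF_A\rangle\wedge d\theta ,
\]
and by \eqref{variation} the average of this form under the circle action is $d\big(\Psi(h_i)\,\theta\wedge d\theta\big)$. We apply Stokes' theorem. The spherical ends contribute nothing, since $\Psi(1)=0$. The result is $-\int\langle G_0\wedge G_0\rangle=\cE(A)$.

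On the $i^{\rm th}$ spherical end, $G=G_0-\ep\Phi_i\,dt\wedge\theta$. Let $B_{i,t}$ be the restriction of $A$ to the slice $\{t\}\times S^3$ of this end. Expanding the square gives
\begin{equation}\label{identity}
 \|G^-\|^2-\|G^+\|^2=\cE(A)+2\sum_{i\in T\setminus S}\int\ep(t)\,I(B_{i,t})\,dt .
\end{equation}
The restriction of $G$ to the slice is $F_{B_{i,t}}-\Phi_i\,d\theta$. By Lemma \ref{key}, the last term of \eqref{identity} is at most $2\ep_0C_0\|G\|^2=\frac12\|G\|^2$. Under the additional hypothesis it is also at least $-\frac12\|G\|^2$. Both inequalities now follow from $\|G\|^2=\|G^+\|^2+\|G^-\|^2$.
\end{proof}

\subsection{Solutions of Zero Energy}

Suppose $G(A)=0$. On $\R\times\cY$ we then have $\iota_{\partial_s}F_A=0$, so $A$ is independent of $s$ in temporal gauge. Therefore
\begin{equation}\label{samehol}
 G(A)=0\quad\Longrightarrow\quad\hol(\alpha)=\hol(\beta).
\end{equation}
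If $S=T$, the same reasoning shows that $A$ is a constant trajectory.

For the rest of this section let $T=S\sqcup\{i\}$ and $W=W^S_T(0)$, and let $\alpha\in\cR_S$ have $\hol(\alpha)\subset\zeta^i\cU$. We drop the index $i$ from $X_i$, $h_i$ and $\Phi_i$. Let $O=(W\setminus X)\cup X^-$, which is also a subset of $\R\times Y_S$. Let $\rho:X\to(0,1]$ be the function which equals $1$ off the spherical end and satisfies $d\rho=\ep\rho\,dt$. Write $\alpha=d+\xi\,d\tau$ on the $i^{\rm th}$ tube, as in Lemma \ref{partner}, and define
\[
 A_\alpha=\begin{cases}\alpha&\text{on }O,\\ d+\rho\,\xi\,\theta&\text{on }X.\end{cases}
\]
On $X$ this connection has $\Phi=\rho\xi$ and curvature $\rho\xi(d\theta+\ep\,dt\wedge\theta)$, so $G(A_\alpha)=0$. Since $\rho$ decays exponentially, $A_\alpha$ is a connection from $\alpha$ to $\alpha^i$. By \eqref{identity}, $\cE(A_\alpha)=0$.

For an arbitrary connection $A$ on $X$, \eqref{variation} can be rewritten as
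\begin{equation}\label{ode}
 (d_Ah)\,h^{-1}=\ep\,\Phi\,dt-\av(\iota_vG(A)).
\end{equation}
Suppose that $h$ takes values in $\cU$. Then $\Phi=\log h$, and the derivative $D\log_h$ sends $\Phi h$ to $\Phi$. Put $Z=D\log_h\big(\av(\iota_vG(A))\,h\big)$, which is linear in $G(A)$. From \eqref{ode} and \eqref{prime} we obtain
\begin{equation}\label{untwist}
 F_{A'}=G(A)+Z\wedge\theta,\qquad d_{A'}(\Phi/\rho)=-Z/\rho .
\end{equation}

\begin{prop}\label{unique}
Up to gauge, $A_\alpha$ is the only solution of $G(A)=0$ on $W$ with incoming limit $\alpha$.
\end{prop}

\begin{proof}
In temporal gauge, a solution equals $\alpha$ on $O$. By \eqref{ode}, $h$ is parallel on $X$ away from the spherical end, so it is conjugate to $e^\xi$ there. Along each ray $(-\infty,0]\times\{p\}$ of the end, in a parallel frame, $h$ solves the ordinary differential equation $(\partial_th)h^{-1}=\ep\,\psi(h)$. By uniqueness of solutions, $h$ is conjugate to $e^{\rho\xi}$. So $h$ takes values in $\cU$, and \eqref{untwist} shows that $A'$ is flat and $\Phi/\rho$ is $A'$-parallel.

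On the connected set $X^-$ we have $A'=d$. As $X$ is simply connected, this trivialization extends to one over $X$ in which $A'=d$. Then $\Phi=\rho\xi$ and $A=A_\alpha$.
\end{proof}

We use Sobolev spaces with a small positive exponential weight on the spherical ends. Let $L$ be the derivative of $G$ at a connection $A$, and put $\cD^\pm_A=d_A^*\oplus L^\pm$. The deformation operator of \eqref{asd} is $\cD^+_A$.

\begin{prop}\label{regular}
For $A=A_\alpha$, the operator $\cD^+_A$ is invertible.
\end{prop}

\begin{proof}
We show that $\cD_A^+$ and $\cD_A^-$ are both injective, and that their indices add up to zero. Each index is then zero, and the proposition follows.

\emph{Injectivity.} Let $a$ be a compactly supported $1$-form. For small $z\in\R$, the connection $A+za$ has energy zero, and its fiber holonomy on $X$ lies in $\cU$. Apply both inequalities of Proposition \ref{energy} to it and compare the coefficients of $z^2$. This gives $\|La\|\leq2\|L^\pm a\|$, which extends by continuity to all $a\in L^2_1$. So an element $a$ of the kernel of $\cD_A^+$ or $\cD_A^-$ satisfies $La=0$. It is smooth and decays exponentially. We claim that $a=d_Au$ for some $u$. The argument is the linearization of the previous proof.

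On $O$, subtract a form $d_Au$ to remove the $ds$ component of $a$. What remains is independent of $s$, and lies in the kernel of the Hessian of $\cL_S$ at $\alpha$. Since $\alpha$ is non-degenerate, we can choose $u$ so that $a=d_Au$ on $O$.

On $X$, write $a=a'+\dot\Phi\theta$, where $a'$ and $\dot\Phi$ are the variations of $A'=d$ and of $\Phi$. By \eqref{untwist}, $a'$ is closed, and hence exact. By gauge equivariance, $a'=du$ on $X^-$. So $u$ extends over $X$ with $a'=du$. After subtracting $d_Au$, we have $a=0$ on $O$ and $a'=0$ on $X$. Now \eqref{untwist} says that $\dot\Phi/\rho$ is constant, and it vanishes on $X^-$. This proves the claim.

The section $u$ is bounded, because $d_Au$ decays exponentially. Since $d_A^*d_Au=0$, integration by parts gives $a=0$.

\emph{Indices.} By \eqref{ends}, on the spherical end $\cD_A^\pm$ is asymptotic to $\partial_t\pm Q_c$ on coclosed forms, with $c=1\mp\ep_0$. The remaining part of the limiting operator does not involve $c$. Both operators are Fredholm by Lemma \ref{sphere}. Deform $c$ to $0$ in each of them. For $c=0$ the spherical end can be filled in without changing the index \cite[Section 3.3]{Do}. The two filled operators are ASD operators for the two orientations of $\overline W{}^S_T$, up to terms of order zero. On the ends $Y_S$ and $Y_T$ they have matching invertible limits. So the sum of their indices is the index of an ASD operator on the double of $\overline W{}^S_T$. The double has $\kappa=0$, $\sigma=0$ and $\chi=2$, and this index is
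\[
 4N\kappa-\tfrac12(N^2-1)(\chi+\sigma)=-(N^2-1).
\]
By Lemma \ref{sphere}, the index of $\cD_A^+$ does not change as $c$ returns from $0$ to $1-\ep_0$. The index of $\cD_A^-$ changes once as $c$ returns from $0$ to $1+\ep_0$, at $c=1$. There the solutions $e^{(c-1)t}\eta\theta$ of $(\partial_t-Q_c)b=0$ pass from growing to decaying as $t\to-\infty$. So the index rises by $\dim\su(N)=N^2-1$, and the sum of the two indices becomes zero.
\end{proof}

\section{Floer Homology and the Surgery Polygon}\label{floer}

\subsection{The Cube Complex}

For a connection $A$ from $\alpha$ to $\beta$ on $W^S_T(\bs)$, put
\[
 \gr(A)=\ind\cD^+_A+|T\setminus S| .
\]
By a \emph{solution} we now mean a pair $(\bs,A)$ satisfying the equation, up to gauge and simultaneous translation in $s$. Constant trajectories are excluded. The space of solutions has expected dimension $\gr-1$.

As in the last proof, the index of $\cD_A^+$ can be computed on $\overline W{}^S_T$. For generators $\alpha$ and $\beta$, the index theorem for manifolds with cylindrical ends gives
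\[
 \ind\cD^+_A=4N\kappa(A)-\tfrac12(N^2-1)(\chi+\sigma)(\overline W{}^S_T)+\varrho(\alpha)-\varrho(\beta),
\]
where the real number $\varrho$ depends only on the generator. Both $\chi+\sigma$ and $|T\setminus S|$ are additive under composition, so each is the difference of the values at $T$ and at $S$ of a function of the vertex. Hence there is a real function $\fa$ on the set $\bigsqcup_S\cR_S$ of all generators such that
\begin{equation}\label{monotone}
 \cE(A)=\frac{2\pi^2}N\gr(A)+\fa(\alpha)-\fa(\beta).
\end{equation}

To count solutions we add small auxiliary perturbations to \eqref{asd}, which leave the critical points and their Hessians unchanged. The definitions of $\cE$ and $\gr$ stay the same. The next proposition is proved in Subsection \ref{count-proof}. Part (i) is the usual construction of a link surgery cube. Parts (ii) and (iii) say that the results of Section \ref{moduli} survive a small perturbation.

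\begin{prop}\label{count}
The auxiliary perturbations can be chosen so that the following hold for all $S\subseteq T$, $\alpha\in\cR_S$ and $\beta\in\cR_T$.
\begin{itemize}
\item[{\rm(i)}] The set $M(\alpha,\beta)$ of solutions from $\alpha$ to $\beta$ with $\gr=1$ is finite. Let $C_S$ be the $\Z/2$-vector space with basis $\cR_S$. Then $D\alpha=\sum_\beta\#M(\alpha,\beta)\,\beta$ makes $C=\bigoplus_SC_S$ a cube complex, and $(C_S,D^S_S)$ is the Floer complex of $\cL_S$.
\item[{\rm(ii)}] Every element of $M(\alpha,\beta)$ has $\cE\geq0$. If one has $\cE=0$, then $\hol(\alpha)=\hol(\beta)$.
\item[{\rm(iii)}] Suppose that $T=S\sqcup\{i\}$ and $\hol(\alpha)\subset\zeta^i\cU$. Then $M(\alpha,\alpha^i)$ is a single point, and for $\beta\neq\alpha^i$ no element of $M(\alpha,\beta)$ has $\cE=0$.
\end{itemize}
\end{prop}

\subsection{Statement of the Main Theorem}

We use the absolute $\Z/2$-grading of \cite{CDX}, which follows the convention of \cite[Section 25.4]{KM07}. A connection from $\alpha$ to $\beta$, on a cobordism between connected manifolds $Y$ and $Y'$, has index congruent modulo $2$ to
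\begin{equation}\label{parity}
 \deg\alpha-\deg\beta+\tfrac12(N^2-1)\big(\chi+\sigma+b_1(Y')-b_1(Y)\big).
\end{equation}
This applies to any non-degenerate perturbation, and continuation maps preserve the grading.

\begin{theorem}\label{main}
Under the hypothesis of Theorem \ref{polygon}, the complexes $\fC^N_*(Y_{|S|},\gamma_S)$ are the vertices of an exact $N$-cube. Let $q$ be a path of length $k$ which starts at a set with $j$ elements and avoids the connecting edge. Then $f_q$ has degree $k-1$ if $N$ is odd, and degree $k-1+\iota_{j+1}+\dots+\iota_{j+k}$ if $N$ is even.
\end{theorem}

Theorem \ref{polygon} follows by grouping the vertices by cardinality.

\subsection{Proof of the Main Theorem}

We first show that $(C,D)$ is acyclic. By Lemma \ref{group}(i), we can assign to each conjugacy class in $\SU(N)$ an index $i$ such that the class lies in $\zeta^i\cU$. For a generator $\alpha$, let $i(\alpha)$ be the index assigned to $\hol(\alpha)$, and let $S(\alpha)$ be the vertex to which $\alpha$ belongs. Call $\alpha$ a \emph{lower} generator if $i(\alpha)\notin S(\alpha)$, and an \emph{upper} generator otherwise. By Lemma \ref{partner}, the map $\alpha\mapsto\alpha^+:=\alpha^{i(\alpha)}$ is a bijection from the lower generators to the upper ones.

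Consider the square matrix $\langle D\alpha,\beta^+\rangle$, indexed by lower generators $\alpha$ and $\beta$. Its diagonal entries are $1$ by Proposition \ref{count}(iii). The connection $A_\beta$ from $\beta$ to $\beta^+$ has $\cE=0$, and it has $\gr=1$ by Proposition \ref{regular}. Comparing with \eqref{monotone}, every element of $M(\alpha,\beta^+)$ has energy $\fa(\alpha)-\fa(\beta)$.

Suppose that $\langle D\alpha,\beta^+\rangle\neq0$ and $\alpha\neq\beta$. By Proposition \ref{count}(ii), $\fa(\alpha)\geq\fa(\beta)$. If equality holds, then $\hol(\alpha)=\hol(\beta)$, and so $i(\alpha)=i(\beta)$. Since $S(\alpha)$ is contained in $S(\beta)\sqcup\{i(\beta)\}$ and does not contain $i(\alpha)$, we get $S(\alpha)\subseteq S(\beta)$. This inclusion is strict by Proposition \ref{count}(iii).

So the matrix is triangular when the lower generators are ordered first by decreasing $\fa$ and then by increasing $|S|$. It is therefore invertible, and the rank of $D$ is at least $\frac12\dim C$. As $D^2=0$, the complex is acyclic.

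The map $D^S_T$ counts connections of index $1-|T\setminus S|$. By \eqref{iota} and \eqref{parity}, it has degree $1+m_T-m_S$, where
\[
 m_S=|S|+(N^2-1)(\iota_1+\dots+\iota_{|S|}).
\]
The theorem now follows from Proposition \ref{nondeg} and Lemma \ref{complete}. \qed

\section{Perturbations, Regularity and Gluing}\label{regularity}

It remains to prove Propositions \ref{nondeg} and \ref{count}.

\subsection{Critical Points}\label{nondeg-proof}

\begin{proof}[Proof of Proposition \ref{nondeg}]
We start with $\fp=0$, and examine the reducible critical points of $\CS+z\fq_S$ for $0\leq z\leq1$. They are projectively flat on $\cY$. In Case (A) there are none, because a projectively flat connection of coprime rank and degree on $\Sigma$ has no proper parallel subbundle.

In Case (B), a reducible critical point has $h=\pm1$, since $\mu$ is null-homologous in $\cY$. So all $\Phi_i$ vanish and the connection is $\Theta$. Let $a$ be in the kernel of the Hessian at $\Theta$. Then $da=0$ off the tubes, and on each tube $da$ is a multiple of $\av(a(v))\,d\theta$. As in Lemma \ref{sphere}, $\av(a(v))$ is constant on $V_S$. Its value is $\int_\mu a=0$. So $a$ is closed, hence exact, and $\Theta$ is non-degenerate.

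By compactness, these conclusions persist when a small $\fp$ is added. The continuation argument for the invariance of Floer homology \cite[Chapter 5]{Do}, \cite[Section 3]{KM11a} requires no more than this along the path of perturbations. (In Case (B), cut the path into short steps. A continuation trajectory from $\Theta$ to $\Theta$ then has $\kappa\geq0$, and its index is $8\kappa-3$ because there is no spectral flow at $\Theta$. So the usual dimension count applies.) With Lemma \ref{identify}, this gives the last assertion.

For non-degeneracy, again take $\fp=0$, and let $\alpha$ be an irreducible critical point of $\cL_S$. We claim that $\alpha|_\cY$ is irreducible, and that the kernel of the Hessian, modulo gauge, injects into $H^1(\cY;\ad\alpha)$.

For $i\in S$, choose a $1$-form $\ell_i$ on $V_S$, pulled back from $\Delta$, such that $d\ell_i$ equals $d\theta$ on the $i^{\rm th}$ tube and vanishes elsewhere. For connections on $V_S$, put
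\[
 B^\flat=B-\sum_{i\in S}\psi(\zeta^{-i}h)\,\ell_i .
\]
This does not change $h$, so $B\mapsto B^\flat$ is an equivariant diffeomorphism. By \eqref{variation}, it carries solutions of \eqref{critical} to projectively flat connections, and solutions of the linearized equation to closed forms.

An automorphism of $\alpha|_\cY$ restricts to an automorphism of $\alpha^\flat$ on $\partial V_S$. It extends over $V_S$ because $\pi_1(\partial V_S)\to\pi_1(V_S)$ is onto, and the extension preserves $\alpha$. So $\alpha|_\cY$ is irreducible. Next let $a$ be in the kernel of the Hessian and exact on $\cY$. We may assume that it vanishes on $\cY$. The corresponding variation of $\alpha^\flat$ defines a class in
\[
 H^1(V_S,\partial V_S;\ad\alpha^\flat)\cong H_2(V_S;\ad\alpha^\flat)=0 .
\]
Hence $a=d_\alpha u$ for a section $u$ vanishing on $\cY$. This proves the claim.

At an irreducible projectively flat connection on $\cY$, each non-zero class in $H^1(\cY;\ad\alpha)$ is detected by the derivative of a cylinder function supported in $\cY$ \cite[Section 5.5]{Do}, \cite[Section 3]{KM11a}. The irreducible critical sets are compact. So there is a finite dimensional space of such functions which detects the kernels of the Hessians at all irreducible critical points, for all $S$. By Sard's theorem, almost every small $\fp$ in this space makes all critical points of all the $\cL_S$ non-degenerate. They are then finite in number.
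\end{proof}

\subsection{Moduli Spaces}\label{count-proof}

Equation \eqref{asd} is the ASD equation with a uniformly bounded holonomy perturbation. On every end, and on every long cylinder between the handles, it is the gradient flow of a perturbed Chern--Simons functional with non-degenerate critical points. We use the following standard facts about such equations. See \cite[Chapters 3--5]{Do} for the general theory, \cite[Section 3]{Kr} and \cite[Section 3]{KM11a} for higher rank and holonomy perturbations, and \cite[Sections 3 and 6]{KM11b} for families obtained by translating disjoint pieces of a cobordism.

\medskip\noindent\emph{Transversality.}
There are arbitrarily small perturbations $\fp_R$ of $\cL_R$, vanishing near its critical points and creating no new ones, for which all trajectories with an irreducible limit are regular. We switch these on by cut-off functions along the ends and long cylinders modeled on $Y_R$. Over a compact set of parameters $\bs$, all solutions with an irreducible limit can then be made regular by an arbitrarily small, compactly supported holonomy perturbation of the kind used in \cite{Kr}. This can be done relative to a closed set of parameters over which they are already regular. These two kinds of terms are our auxiliary perturbations.

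\medskip\noindent\emph{Compactness.}
Take a sequence of solutions from $\alpha$ to $\beta$ with fixed $\cE$ and $\gr$, for a convergent sequence of auxiliary perturbations. A subsequence converges weakly to a chain of solutions $A_1,\dots,A_m$ on cobordisms $W^{R_{j-1}}_{R_j}$, with matching limits, where $S=R_0\subseteq\dots\subseteq R_m=T$. Moreover
\begin{equation}\label{limit}
 \cE=\sum_j\cE(A_j)+8\pi^2n,\qquad\gr=\sum_j\gr(A_j)+4Nn+3b .
\end{equation}
Here $b$ is the number of intermediate limits equal to $\Theta$, which is zero in Case (A). The integer $n\geq0$ is the charge lost to bubbles and to trajectories on $\R\times S^3$. By Lemma \ref{sphere}, such a trajectory has the product connection at both ends, so it carries a positive integer charge just as a bubble does. If $n=0$ and $m=1$, the convergence is strong.

\medskip\noindent\emph{Gluing.}
A chain of two regular solutions with $\gr=1$, whose limits are all irreducible, is the limit of exactly one end of the space of solutions with $\gr=2$. The solutions far out on this end are regular.

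\begin{proof}[Proof of Proposition \ref{count}]
The cut-off terms change \eqref{identity} by at most a constant times $\max_R\sup|\fp_R|$. The compactly supported terms make the self-dual part of the perturbed curvature small in $L^2$ rather than zero. So the proof of Proposition \ref{energy} shows that all solutions have $\cE\geq-\delta$, where $\delta$ tends to zero with the auxiliary perturbations.

We first deal with solutions from $\Theta$ to $\Theta$ in Case (B), which need not be regular. Since $\mu$ is null-homologous in $\cY$, the value $h=\pm1$ of $\hol(\Theta)$ does not depend on $S$. We have $\fq_S(\Theta)=\fp(\Theta)+2\sum_{i\in S}\Psi(\zeta^{-i}h)$ and $\Psi\geq0$. So such a solution has $8\pi^2\kappa\geq-\delta-2\sup|\fp|$. As $4\kappa$ is an integer and the perturbations are small, $\kappa\geq0$. The cobordisms have $\chi+\sigma=0$, so the index is $8\kappa-3$. Thus $\gr\geq-3$ for these solutions.

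(i) We choose the auxiliary perturbations by induction on $|T\setminus S|$, so that:
\begin{itemize}
\item[$(*)$] solutions with at least one irreducible limit have $\gr\geq1$, and solutions with two irreducible limits and $\gr\leq2$ are regular.
\end{itemize}
Consider a limiting chain whose pieces satisfy $(*)$. If $\alpha$ or $\beta$ is irreducible, at most $b$ pieces run from $\Theta$ to $\Theta$, and \eqref{limit} gives $\gr\geq1$. If both are irreducible and $b>0$, at most $b-1$ pieces do, and $\gr\geq5$. So if both are irreducible and $\gr\leq2$, then
\begin{equation}\label{nobubble}
 n=b=0,\qquad m\leq\gr .
\end{equation}

When the coordinates of $\bs$ separate into distant clusters, we use the perturbations already chosen for the clusters. By the preceding count, compactness and gluing, $(*)$ then holds for $\bs$ outside a compact subset of $\R^{T\setminus S}/\R$. Over that subset we use transversality. This completes the induction.

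By \eqref{nobubble}, each $M(\alpha,\beta)$ is finite. The solutions from $\alpha$ to $\beta$ with $\gr=2$ form a $1$-manifold, whose ends correspond to the points of
\[
 \bigsqcup_{S\subseteq R\subseteq T}\ \bigsqcup_{\gamma\in\cR_R}M(\alpha,\gamma)\times M(\gamma,\beta).
\]
The number of ends is even, so $D^2=0$.

(ii) By \eqref{monotone}, the energy of an element of $M(\alpha,\beta)$ depends only on the pair $(\alpha,\beta)$, and there are finitely many pairs. Fix a pair for which this energy is at most $0$. Suppose that $M(\alpha,\beta)$ is non-empty for a sequence of auxiliary perturbations tending to zero. In the limit we obtain a chain of solutions of \eqref{asd}. By \eqref{limit} and Proposition \ref{energy}, the energy is $0$, $n=0$, and each piece has $G=0$. Then \eqref{samehol} gives $\hol(\alpha)=\hol(\beta)$. So (ii) holds once the auxiliary perturbations are small enough.

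(iii) In this case the chain just obtained has a single piece, because a solution of $G=0$ on a cylinder is constant. By Proposition \ref{unique}, this piece is $A_\alpha$. So $\beta=\alpha^i$, and the convergence is strong. By Proposition \ref{regular} and the implicit function theorem, for each small auxiliary perturbation there is exactly one solution near $A_\alpha$, and it has $\gr=1$. All elements of $M(\alpha,\alpha^i)$ have the same energy as $A_\alpha$, which is $0$. Hence there are no others.
\end{proof}

\end{document}
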